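\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\Tmf}{\mathrm{Tmf}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\BP}{\mathrm{BP}}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
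\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\begin{document}
\title{Constructing and classifying commutative ring spectra\\ with polynomial homotopy on two generators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which graded polynomial rings on two generators over a subring of $\Q$ are homotopy rings of $\E_\infty$-rings of finite height. The answer is a numerical condition on the two degrees at each prime. Necessity comes from an analogue of Igusa's theorem for $\E_\infty$-rings, and sufficiency from a construction of Frobenius lifts on weighted projective lines. Over $\Z[\frac1n]$ at most six pairs of degrees occur. Over $\Z$ exactly one occurs, and it has a continuum of realisations.
\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
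\section*{Introduction}

This article solves the two-variable case of a realisation problem: which polynomial rings are homotopy rings of $\E_\infty$-rings of finite height (Theorem~\ref{tha})? A calculation with power operations shows that the Hasse invariant of such a ring spectrum has no repeated factor (Theorem~\ref{thb}). A gluing construction shows that this is essentially the only restriction (Theorem~\ref{thc}). We then assemble the answers at different primes and find that, globally, the possible degrees are those seen in rings of modular forms (Theorem~\ref{thd}).

\subsection*{Motivation}

Steenrod asked which graded polynomial rings are cohomology rings of spaces. The answer, completed by Andersen--Grodal \cite{AG}, is a list of permitted degrees which depends on the primes not inverted in the coefficients. One can ask the same question about homotopy rings of $\E_\infty$-rings. Some hypothesis is needed, since every evenly graded commutative ring is realised by a differential graded algebra with zero differential. We exclude such examples by asking for finite height.

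In one variable, $\ku$ and its $p$-local summands provide examples. In two variables there is $\tmf[\frac16]$, with homotopy ring $\Z[\frac16][c_4,c_6]$, and a few relatives attached to other modular curves and to Shimura curves. Each of these lives on a weighted projective line which happens to be a moduli space of abelian varieties. Such coincidences do not say which degrees are possible in general, nor which are impossible.

The question is a form of Goerss' realisation problem \cite{Goe}, which asks when a stack flat over the moduli of formal groups carries a sheaf of $\E_\infty$-rings. Here the stack is a weighted projective line and the formal group is allowed to vary.

\subsection*{Main results}

Let $P$ be a nonempty set of primes and let $\Z_P\subseteq\Q$ be the ring in which the other primes are inverted. A ring spectrum $R$ with even homotopy is complex orientable, so at each prime $p$ it has Hasse invariants $v_1,v_2,\dots$.

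\begin{defn}
Let $a,b\geq1$. An $\E_\infty$-ring $R$ is \emph{polynomial of type $(a,b)$ over $\Z_P$} if
\[\pi_*R\cong\Z_P[x,y],\qquad |x|=2a,\quad |y|=2b,\]
and $R$ has \emph{finite height}, meaning that $\pi_*R/(p,v_1,v_2,\dots)$ is finite for each $p\in P$. We use the same terminology over $\Z_p$.
\end{defn}

Finite height is the form taken here by the fp condition of Mahowald--Rezk \cite{MR}.

\begin{defn}
A pair $(a,b)$ is \emph{$p$-admissible} if $a$ and $b$ divide $p^2-1$ and
\[p-1=\varepsilon a+\varepsilon' b+d\cdot\lcm(a,b)\qquad\text{for some }\varepsilon,\varepsilon'\in\{0,1\}\text{ and some integer }d\geq0.\]
\end{defn}

\begin{theoremalph}\label{tha}
There is a polynomial $\E_\infty$-ring of type $(a,b)$ over $\Z_P$ if and only if $(a,b)$ is $p$-admissible for every $p\in P$.
\end{theoremalph}

Igusa proved that the Hasse invariant of the universal elliptic curve has simple zeros. Necessity in Theorem~\ref{tha} rests on the fact that an $\E_\infty$-structure alone forces this.

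\begin{theoremalph}\label{thb}
Let $A$ be an even periodic $\E_\infty$-ring such that $\pi_0A$ is smooth of relative dimension one over $\Z_{(p)}$. Let $\m\ni p$ be a maximal ideal at which the formal group of $A$ has finite height $h\geq2$. Then $h=2$, and $v_1$ has a simple zero at the point $\m$ of the curve $\Spec\pi_0A/p$.
\end{theoremalph}

Sufficiency holds in a stronger form, where the supersingular points may be placed anywhere.

\begin{theoremalph}\label{thc}
Let $p$ be odd, let $(a,b)$ be $p$-admissible, and let $f\in\F_p[x,y]$ be any squarefree homogeneous polynomial of degree $2(p-1)$. There is a polynomial $\E_\infty$-ring of type $(a,b)$ over $\Z_p$ whose Hasse invariant $v_1$ is a unit multiple of $f$.
\end{theoremalph}

Admissibility at almost all primes is very restrictive.

\begin{theoremalph}\label{thd}
Let $n\geq1$ and $a\leq b$. There is a polynomial $\E_\infty$-ring of type $(a,b)$ over $\Z[\frac1n]$ if and only if $ab$ is invertible in $\Z[\frac1n]$ and $(a,b)$ is one of
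\[(1,1),\quad(1,2),\quad(1,3),\quad(2,2),\quad(2,4),\quad(4,6).\]
Over $\Z$ only the type $(1,1)$ occurs, and it has $2^{\aleph_0}$ realisations which are pairwise inequivalent as homotopy ring spectra.
\end{theoremalph}

\subsection*{Outline}

\begin{itemize}
\item In \S\ref{calc}, we compute the first term of a power operation and deduce Theorem~\ref{thb}. The same computation describes the pole of the $K(1)$-local Frobenius lift at a supersingular point.
\item In \S\ref{cons}, we use this pole to construct a Frobenius lift on the ordinary part of a weighted projective line. We then glue $K(1)$-local and $K(2)$-local $\E_\infty$-rings to prove Theorems~\ref{thc} and~\ref{tha}.
\item In \S\ref{appl}, we prove Theorem~\ref{thd} and list the admissible pairs at small primes.
\end{itemize}

\subsection*{Past and future work}

The six types of Theorem~\ref{thd} are realised, after inverting suitable primes, by the connective covers of $\Tmf_1(5)$, $\Tmf_1(4)$, $\Tmf_1(3)$, $\Tmf(2)$, $\Tmf_1(2)$ and $\Tmf$; see \cite{HL16,Mei}. Davies' height two Adams summands \cite{Dav} realise $(4,12)$, $(6,12)$ and $(12,12)$ at the primes $5$, $7$ and $13$, respectively. The type $(p-1,p^2-1)$ is that of $\BP\langle2\rangle$, which was realised by Lawson--Naumann at $p=2$ \cite{LN} and by Hill--Lawson at $p=3$ \cite{HL10}. We know of no earlier determination of the possible types at any prime.

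The closest work to ours is \cite{LN}, where realising $\BP\langle2\rangle$ is reduced to asking whether a certain subring is closed under a $K(1)$-local power operation. That reduction, and our gluing, follow the construction of $\tmf$ by Goerss--Hopkins--Miller as presented by Behrens \cite{Beh}. Our additional step is to change coordinates at the supersingular points until the analogous closure condition holds. Frobenius lifts on curves with supersingular singularities also appear in Mochizuki's theory of ordinary curves \cite{Moc}, which we do not use. The calculation of \S\ref{power} is in the style of Ando \cite{And} and Hahn \cite{Hah}; for elliptic curves it reflects the Kronecker congruence.

We prove nothing about three or more generators, and we do not classify the realisations of a given type.

\subsection*{Conventions}

Elements of degree $2j$ have \emph{weight} $j$. A \emph{form} is a homogeneous polynomial. A ring spectrum $A$ is \emph{even periodic} if its odd homotopy vanishes, $\pi_2A$ is invertible over $\pi_0A$, and $\pi_{2j}A\cong(\pi_2A)^{\otimes j}$ for all $j$. In this case $\pi_2A$ is the module $\omega$ of invariant differentials on the formal group of $A$. We put $I_n=(p,v_1,\dots,v_{n-1})$. A \emph{Frobenius lift} is a ring endomorphism which reduces to the $p$th power map modulo $p$. We write $\sigma$ for the Frobenius lift on Witt vectors.

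\section{Calculations}\label{calc}

In this section, we find the restrictions on the degrees. The key calculation is in \S\ref{power}. It is applied in \S\ref{proofb} and converted into arithmetic in \S\ref{forms}.

\subsection{A power operation}\label{power}

Let $\kappa$ be a finite product of finite fields of characteristic $p$. Put
\[W=W(\kappa),\qquad O=W[[t]],\qquad K=O[t^{-1}]^\wedge_p.\]
We give $K$ the inverse limit of the $t$-adic topologies on the rings $K/p^n$. As $t$ is a $p$-basis of $K/p$, a Frobenius lift $\varphi$ on $K$, or on $K/p^n$, is determined by $\varphi(t)$ and is given by
\[\varphi\Big(\sum c_it^i\Big)=\sum\sigma(c_i)\varphi(t)^i.\]
For an integer $m$, define
\[K_m=\Big\{\sum c_it^i\in K\ \Big|\ i+(p+1)\,\mathrm{ord}_p(c_i)\geq m\text{ for all }i\Big\}.\]
These subgroups are closed, and they satisfy
\begin{equation}\label{filt}
K_mK_{m'}\subseteq K_{m+m'},\qquad K_m\cap pK=pK_{m-p-1},\qquad K_m\subseteq t^{m-(p+1)n}O+p^{n+1}K.
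\end{equation}
In particular, $K_m$ tends to zero as $m\to\infty$, and $1+K_1$ is a group.

If $C$ is a $K(1)$-local $\E_\infty$-ring, then $\pi_0C$ has a natural Frobenius lift $\psi$. For $C$ even periodic with torsion-free homotopy, $\psi$ is the total power operation $\pi_0C\to C^0(B\Sigma_p)$ taken modulo the transfer ideal \cite{Hop}. Recall also that a $p$-local even periodic $\E_\infty$-ring is $K(n)$-local exactly when it is $I_n$-complete and $I_{n+1}$ is the unit ideal \cite[Th.4.5.2]{Ell2}.

\begin{prop}\label{pole}
Let $A$ be an even periodic $\E_\infty$-ring with $\pi_0A=O$ whose formal group has height exactly two over $\kappa=O/(p,t)$.
\begin{enumerate}
\item Modulo $p$, the Hasse invariant $v_1$ is a unit multiple of $t$. Hence $A^\circ=A[t^{-1}]^\wedge_p$ is $K(1)$-local.
\item The Frobenius lift $\psi$ on $\pi_0A^\circ=K$ satisfies $\psi(t)=t^p+p\theta$ with $\theta\in c/t+K_0$, where $c\in W^\times$ is a Teichm\"uller element.
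\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\kappa$ is a field. Choose a $p$-typical coordinate $z$ on the formal group $G$ of $A$, so $A^0(BC_p)=O[[\xi]]/[p](\xi)$. The transfer ideal is generated by $[p](\xi)/\xi$. This is a power series in $\eta=\xi^{p-1}$ of the form
\[\langle p\rangle=p+u\eta+\eta^2r(\eta),\qquad u\equiv v_1\bmod p.\]
The total power operation takes values in the $\F_p^\times$-invariants, and restricts to the $p$th power on the trivial group. It therefore induces a ring map
\[\mathsf P\colon O\to D=O[[\eta]]/\langle p\rangle,\qquad \mathsf P(t)=t^p+\eta\,\beta(\eta),\qquad \beta\in O[[\eta]].\]

Apply the same operation to $z\in A^0(\mathbf{CP}^\infty)$. By naturality for the multiplication on $\mathbf{CP}^\infty$, the result is a homomorphism $F\colon G\to \mathsf P^*G$ over $D$, and $F(z)\equiv z^p$ modulo $\eta$. Restriction to $S^2$ shows that $F'(0)$ is a unit times the Euler class $\prod_{i=1}^{p-1}[i](\xi)$ of the reduced regular representation. Thus $F'(0)$ is a unit times $\eta$.

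Now work in the quotient $D/(p,t,\eta^2)=\kappa[\eta]/\eta^2$. There we have
\[F(z)^p=z^{p^2},\qquad [p]_G(z)=v_2z^{p^2}+\cdots,\qquad [p]_{\mathsf P^*G}(z)=\mathsf P(v_1)z^p+\cdots,\]
and the last series is a series in $z^p$. Comparing coefficients of $z^{p^2}$ in $F\circ[p]=[p]\circ F$ gives
\[\mathsf P(v_1)=F'(0)\,v_2\neq0.\]
Write $v_1\equiv tw$ modulo $p$, and let $w_0,\beta_0\in\kappa$ be the constant terms of $w$ and $\beta$. The left side equals $w_0^p\beta_0\eta$. Hence $w_0\neq0$, which proves (1), and also $\beta_0\neq0$.

By (1), $u\in w_1t(1+K_1)$ for some $w_1\in W^\times$. The series $\langle p\rangle$ has a unique root $\eta_0\in pK$. Writing $\eta_0=(p/u)Y$, the equation for $Y$ is
\[Y=-1-\frac{p}{u^2}\,Y^2\,r(pY/u).\]
As $p/u^2\in K_{p-1}\subseteq K_1$, iteration gives $Y\in-1+K_1$. By Weierstrass preparation, $K[[\eta]]/\langle p\rangle\cong K$ through $\eta\mapsto\eta_0$. Naturality along $A\to A^\circ$ then gives $\psi(t)=t^p+\eta_0\beta(\eta_0)$. So $\theta=Y\beta(\eta_0)/u$, and (2) follows from $\beta_0\neq0$.
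\end{proof}

\subsection{Proof of Theorem~\ref{thb}}\label{proofb}

We use Hahn's theorem that a $K(n)$-acyclic $\E_\infty$-ring is also $K(n+1)$-acyclic \cite{Hah}.

\begin{proof}[Proof of Theorem~\ref{thb}]
Let $\widehat A$ be the completion of $A$ at $\m$. Then $\pi_0\widehat A\cong W(\kappa)[[t]]$ for a finite field $\kappa$. This ring spectrum is nonzero and $K(h)$-local, so by Hahn's theorem it is neither $K(1)$-acyclic nor $K(2)$-acyclic.

A complex orientable ring in which $v_n$ is nilpotent modulo $I_n$ is $K(n)$-acyclic. Hence $v_1\neq0$ in $\kappa[[t]]$, and $v_2$ is not nilpotent in the Artinian local ring $\kappa[[t]]/v_1$. It follows that $v_2$ is a unit and $h=2$. Now apply Proposition~\ref{pole}(1).
\end{proof}

\begin{cor}\label{squarefree}
If $R$ is a polynomial $\E_\infty$-ring over $\Z_P$ and $p\in P$, then $v_1\in\F_p[x,y]$ is nonzero, squarefree, and coprime to $v_2$.
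\end{cor}

\begin{proof}
Localise $R$ at $p$. Let $q\in\F_p[x,y]$ be an irreducible form dividing $v_1$; if $v_1=0$, take any irreducible form. Since $R$ has finite height, there is a least $h\geq2$ such that $q\nmid v_h$. Let $g\in\pi_*R$ be a homogeneous lift of $v_h$, and consider the graded ring
\[\pi_*R[g^{-1}][w]/(w^{p^h-1}-g)\cong B[w^{\pm1}],\qquad |w|=2,\quad B=\Z_{(p)}[x,y]/(g-1).\]
It is finite \'etale and faithfully flat over $\pi_*R[g^{-1}]$. Graded \'etale algebras over the homotopy ring of an $\E_\infty$-ring lift uniquely to $\E_\infty$-algebras \cite{HP}. So $B[w^{\pm1}]$ is the homotopy ring of an even periodic $\E_\infty$-$R$-algebra.

Euler's identity $ax\,\partial_xg+by\,\partial_yg=(p^h-1)g$ shows that $B$ is smooth of relative dimension one over $\Z_{(p)}$. Choose a maximal ideal $\m$ of $B$ containing $p$ and $q$. The height at $\m$ is $h$. By \'etaleness, the order of $v_1$ at $\m$ is the multiplicity of $q$ in $v_1$. Theorem~\ref{thb} shows that this multiplicity is one and that $h=2$.
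\end{proof}

\subsection{Weighted forms}\label{forms}

\begin{lemma}\label{numerics}
Give $x$ and $y$ the weights $a$ and $b$. The pair $(a,b)$ is $p$-admissible if and only if $\F_p[x,y]$ contains a squarefree form $f_1$ of weight $p-1$ and a form $f_2$ of weight $p^2-1$ coprime to it. In this case, such an $f_2$ exists for every choice of $f_1$.
\end{lemma}

\begin{proof}
Put $l=\lcm(a,b)$, $X=x^{l/a}$ and $Y=y^{l/b}$. A form divisible by neither $x$ nor $y$ is a binary form in $X$ and $Y$. So a squarefree $f_1$ equals $x^\varepsilon y^{\varepsilon'}H(X,Y)$ with $\varepsilon,\varepsilon'\in\{0,1\}$, which gives the required expression for $p-1$. If $f_1$ and $f_2$ are coprime, one of them is not divisible by $x$, and so contains a pure power of $y$. Hence $b\mid p^2-1$, and likewise $a\mid p^2-1$.

Conversely, for each $d\geq1$ choose an irreducible binary form $H_d$ of degree $d$ over $\F_p$, with $H_1=X+Y$, and put $H_0=1$. The binomials $X-cY$ with $c\in\overline\F_p^\times$ are irreducible in $\overline\F_p[x,y]$, because $l/a$ and $l/b$ are coprime. Thus $H_d(X,Y)$ is irreducible in $\F_p[x,y]$ for $d\geq1$. If $(a,b)$ is $p$-admissible, we may take $f_1=x^\varepsilon y^{\varepsilon'}H_d(X,Y)$. The form $f_2=H_{(p^2-1)/l}(X,Y)$ is irreducible of weight greater than $p-1$, so it is coprime to every nonzero form of weight $p-1$.
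\end{proof}

\section{Constructions}\label{cons}

In this section, we prove Theorems~\ref{thc} and~\ref{tha}. The realisation results we need are recalled in \S\ref{background}. In \S\ref{straight}, we show that a change of coordinate absorbs any pole-free perturbation of the Frobenius lift of Proposition~\ref{pole}. This is globalised in \S\ref{proofc}. The prime $p$ is odd until \S\ref{proofa}.

\subsection{Homotopy-theoretic background}\label{background}

The following is the Goerss--Hopkins--Miller theorem \cite{GH}, in the generality of \cite[Th.5.0.2]{Ell2}.

\begin{theorem}\label{ghm}
To a formal group $\Gamma$ of exact height two over a perfect $\F_p$-algebra $\kappa$ is attached an even periodic $\E_\infty$-ring $E(\kappa,\Gamma)$, functorially in the pair $(\kappa,\Gamma)$. Its formal group is the universal deformation of $\Gamma$.
\end{theorem}

Thus a universal deformation $G$ over $O=W(\kappa)[[t]]$ determines a Frobenius lift on $K$, as in Proposition~\ref{pole}. We call it the \emph{canonical Frobenius lift} of $G$. It is natural for isomorphisms of pairs $(O,G)$ and for extensions of $\kappa$.

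An \emph{ordinary triple} $(B,\varphi,G)$ consists of a $p$-complete torsion-free ring $B$, a Frobenius lift $\varphi$ on $B$, and a formal group $G$ over $B$ of height one modulo $p$. A morphism is a ring map commuting with the Frobenius lifts, together with an isomorphism of formal groups over the target. Call an $\E_\infty$-ring \emph{ordinary} if it is $K(1)$-local and even periodic with torsion-free homotopy. Each ordinary $\E_\infty$-ring has an underlying ordinary triple.

\begin{theorem}[Goerss--Hopkins]\label{kone}
Let $(B,\varphi,G)$ be an ordinary triple with $B/p$ smooth over $\F_p$. It underlies an ordinary $\E_\infty$-ring $A$. For any ordinary $A'$, the set $\pi_0\Map(A,A')$ is the set of morphisms of triples, and the higher homotopy groups of $\Map(A,A')$ are $\Z_p$-modules.
\end{theorem}

This is \cite[Th.7.1 \& Lm.7.5]{Beh}, translated as follows. The $p$-adic $K$-theory of an ordinary $\E_\infty$-ring is, in degree zero, the ring $V$ classifying isomorphisms $\widehat\G_m\cong G$ \cite[Lm.6.1]{Beh}. Modulo $p$ this is a pro-\'etale $\Z_p^\times$-torsor over $B$, so $\varphi$ extends uniquely to $V$. Morphisms of triples are therefore the same as morphisms of the associated $\theta$-algebras. Smoothness and the torsor property make the Andr\'e--Quillen groups $H^s(-,-[t])$ vanish when $s>1$ or $t$ is odd, and the theorem follows.

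We need this equivariantly for groups of order prime to $p$; compare \cite[\S1.3]{Dav}.

\begin{lemma}\label{equivariant}
In Theorem~\ref{kone}, let $H$ be a finite group of order prime to $p$. Every action of $H$ on $(B,\varphi,G)$ lifts to an action on $A$. If $H$ acts on $A$ and $A'$, every equivariant morphism of their triples lifts to an equivariant map $A\to A'$.
\end{lemma}

\begin{proof}
Both claims ask for a section of a fibration over $BH$ whose fibre is connected and has $\Z_p$-modules as homotopy groups. The obstructions lie in the positive-degree cohomology of $H$ with coefficients in these groups, which vanishes.
\end{proof}

\subsection{Straightening Frobenius lifts}\label{straight}

Keep the notation of \S\ref{power}. Let a finite group $\Delta$ act continuously on $O$, with $\delta(t)=\chi(\delta)t$ for Teichm\"uller elements $\chi(\delta)\in W^\times$. An element $z\in K$ has \emph{type $\chi^i$} if $\delta(z)=\chi(\delta)^iz$ for all $\delta\in\Delta$.

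Every element of $K$ has a unique expansion $\sum[c_{ij}]p^jt^i$ with $c_{ij}\in\kappa$. If the element has type $\chi^r$, then so does any part of this sum selected by a condition on $(i,j)$.

\begin{lemma}\label{local}
Let $\psi$ be a $\Delta$-equivariant Frobenius lift on $K$ satisfying the conclusion of Proposition~\ref{pole}(2), and let $n\geq0$. Let $\varphi$ be a $\Delta$-equivariant Frobenius lift on $K/p^{n+2}$ with
\[\varphi(t)\equiv\psi(t)+p^{n+1}\gamma\pmod{p^{n+2}},\qquad\gamma\in O.\]
Then there is a $\Delta$-equivariant continuous $W$-algebra automorphism $g$ of $O$ such that
\[g(t)-t\in t^2(p,t)^n\qquad\text{and}\qquad\varphi\equiv g\psi g^{-1}\pmod{p^{n+2}}.\]
\end{lemma}

\begin{proof}
We may choose $\gamma$ of type $\chi^p$, and lift $\varphi$ to $K$ by setting $\varphi(t)=\psi(t)+p^{n+1}\gamma$. Note that $\varphi(t)\in K_p$. Regard $\theta$ as a Laurent series in one variable. For $s\in t+t^2O$, put
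\[e(s)=\frac{\varphi(s)-s^p}{p}-\theta(s).\]
We seek $s$ of type $\chi$ with $e(s)\in p^{n+1}K$, and then $g(t)=s$ gives the required congruence.

We claim that for $m\geq0$ and $k\in t^2O\cap K_{m+2}$,
\begin{equation}\label{linear}
e(s+k)\equiv e(s)+ck/t^2\pmod{K_{m+1}}.
\end{equation}
Indeed, we have
\[e(s+k)-e(s)=\frac{\varphi(k)-k^p}{p}-\frac{(s+k)^p-s^p-k^p}{p}-\big(\theta(s+k)-\theta(s)\big).\]
We treat the three terms in turn.
\begin{itemize}
\item Every monomial of $k$ has $t$-exponent at least two, so $\varphi(k)\in K_{m+2+2(p-1)}=K_{m+2p}$. The same group contains $k^p$. By (\ref{filt}), the first term lies in $K_{m+p-1}\subseteq K_{m+1}$.
\item The second term is an integral combination of the products $s^{p-i}k^i$ with $0<i<p$, so it lies in $K_{m+1}$.
\item Since $k/s\in K_{m+1}$, we have $(s+k)^i-s^i\in K_{i+m+1}$ for every integer $i$. So the part of $\theta$ in $K_0$ contributes an element of $K_{m+1}$. The part $c/t$ contributes $-ck/(s(s+k))$ to $\theta(s+k)-\theta(s)$, and this is congruent to $-ck/t^2$.
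\end{itemize}
This proves (\ref{linear}).

We now construct $s_m$ of type $\chi$, for $m\geq(p+1)n$, such that $e(s_m)\in K_m+p^{n+1}K$. Begin with $s_{(p+1)n}=t$, for which $e(t)=p^n\gamma$. Given $s_m$, let $\tilde e$ be the sum of the terms of $e(s_m)$ with $p$-exponent at most $n$. Then $\tilde e\in K_m$. It has \emph{no pole}, since its exponents satisfy $i\geq m-(p+1)n\geq0$. Therefore $k=-c^{-1}t^2\tilde e$ lies in $t^2O\cap K_{m+2}$, and (\ref{linear}) shows that $s_{m+1}=s_m+k$ has the required property. Both $\tilde e$ and $c/t$ have type $\chi^p$, so $k$ has type $\chi$.

The $s_m$ converge to some $s\in O$ with $s-s_m\in t^2O\cap K_{m+2}$. By (\ref{linear}), $e(s)\in K_m+p^{n+1}K$ for all large $m$, so $e(s)\in p^{n+1}K$. Finally, $s-t$ lies in $t^2O\cap K_{(p+1)n+2}\subseteq t^2(p,t)^n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thc}}\label{proofc}

Put $f_1=f$, choose $f_2$ using Lemma~\ref{numerics}, and lift both to forms over $\Z_p$. Let $\X$ be the $p$-adic completion of the weighted projective line
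\[\big(\Spec\Z_p[x,y]\smallsetminus\{x=y=0\}\big)/\G_m,\]
and let $\X_0$ be its reduction modulo $p$. These are smooth Deligne--Mumford stacks, as $p\nmid ab$. We use the following standard facts:
\begin{itemize}
\item $\bigoplus_jH^0(\X,\OO(j))=\Z_p[x,y]$;
\item $H^1(\OO(j))=0$ on $\X$ and on $\X_0$ for $j>-a-b$;
\item the tangent bundle $T$ is $\OO(a+b)$;
\item $\mathrm{Pic}(\X_0)$ is infinite cyclic, generated by $\OO(1)$.
\end{itemize}
The graded map $\BP_*\to\Z_p[x,y]$ sending $v_1\mapsto f_1$, $v_2\mapsto f_2$ and the other generators to zero defines a formal group $G^0$ on $\X$. This is only a first approximation to the formal group we will realise.

Let $S\subseteq\X_0$ be the divisor $f_1=0$. Its complement in $\X$ is
\[U=\Spf B/\mu,\qquad B=\big(\Z_p[x,y]/(f_1-1)\big)^\wedge_p,\quad\mu=\F_p^\times,\]
and $B/p$ is smooth by Euler's identity. Since $f_2$ is invertible along $S$, the formal neighbourhood of $S$ is
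\[N=\Spf O/\Delta,\qquad O=\big(W(\F_{p^2})[x,y]/(f_2-1)\big)^\wedge_{(p,f_1)},\quad\Delta=\F_{p^2}^\times\rtimes\mathrm{Gal}(\F_{p^2}/\F_p).\]
Both $\mu$ and $\F_{p^2}^\times$ act through the weights and Teichm\"uller lifts. The orders of $\mu$ and $\Delta$ are prime to $p$.

Because $f_1$ is squarefree, $O=W(\kappa)[[t]]$ with $t=f_1$ and $\kappa$ a finite product of finite fields. The action of $\Delta$ is as in \S\ref{straight}. Over $O$ we have $v_1=t$ and $v_2=1$, so $G^0$ is a $\Delta$-equivariant universal deformation. Let $\psi$ be its canonical Frobenius lift, which is $\Delta$-equivariant.

Write $N^\circ=\Spf K/\Delta$ for the punctured neighbourhood, where $K$ has its $p$-adic topology. Formal gluing along $S$ applies modulo each power of $p$. It shows that line bundles on $U$ and $N$, identified over $N^\circ$, glue to a line bundle on $\X$. It also gives, for a line bundle $L$ on $\X$ or $\X_0$, an exact sequence
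\begin{equation}\label{mv}
0\to H^0(L)\to L(U)\oplus L(N)\to L(N^\circ)\to H^1(L)\to0.
\end{equation}

Let $\Spf K'=\Spf B\times_\X\Spf K$. This is a $\mu$-torsor over $\Spf K$ with a commuting action of $\Delta$. The map $B/p\to K'/p$ is relatively perfect, so a Frobenius lift on $B$ extends uniquely to $K'$. Hence a $\mu$-equivariant Frobenius lift on $B$ \emph{restricts} to a $\Delta$-equivariant Frobenius lift on $K=(K')^\mu$.

\begin{prop}\label{global}
There are a $\mu$-equivariant Frobenius lift $\varphi$ on $B$ and a $\Delta$-equivariant continuous $W$-algebra automorphism $g$ of $O$, with $g(t)\in t+t^2O$, such that $\varphi$ restricts to $g\psi g^{-1}$.
\end{prop}

\begin{proof}
We construct equivariant Frobenius lifts $\varphi_n$ on $B/p^{n+1}$ and automorphisms $g_n$ such that $\varphi_n$ restricts to $\psi_n=g_n\psi g_n^{-1}$ modulo $p^{n+1}$. For $n=0$, take the Frobenius and the identity.

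Suppose $\varphi_n$ and $g_n$ are given, and put $t_n=g_n(t)$. Write $\mathrm{Fr}$ for the absolute Frobenius of $\X_0$. As $B$ is smooth and $|\mu|$ is prime to $p$, the equivariant lifts of $\varphi_n$ to $B/p^{n+2}$ form a nonempty torsor under $(\mathrm{Fr}^*T)(U)$. The difference between one such lift and $\psi_n$, divided by $p^{n+1}$, is an element of $(\mathrm{Fr}^*T)(N^\circ)$.

Now $\mathrm{Fr}^*T=\OO(p(a+b))$ has vanishing $H^1$. By (\ref{mv}), we may choose the lift $\varphi_{n+1}$ so that this difference lies in $(\mathrm{Fr}^*T)(N)$. In other words,
\[\varphi_{n+1}(t_n)\equiv\psi_n(t_n)+p^{n+1}\gamma\pmod{p^{n+2}},\qquad\gamma\in O.\]
The series expressing $\psi_n(t_n)$ in terms of $t_n$ is the series expressing $\psi(t)$ in terms of $t$. So Lemma~\ref{local} applies in the coordinate $t_n$. It produces $g_{n+1}$ with $t_{n+1}-t_n\in t^2(p,t)^n$.

The $\varphi_n$ converge to some $\varphi$, and the $t_n$ converge to some $t_\infty\in t+t^2O$. Modulo any fixed power of $p$, we have $\varphi(t_n)=t_n^p+p\theta(t_n)$ for large $n$, and $t_n\to t_\infty$ in the $t$-adic topology. The same equation therefore holds for $t_\infty$. Put $g(t)=t_\infty$.
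\end{proof}

Let $G^1$ be the base change of $G^0|_N$ along $g$. Its canonical Frobenius lift is $g\psi g^{-1}$. It need not agree with $G^0|_U$ over $N^\circ$, and we correct this by twisting.

\begin{prop}\label{groups}
There are formal groups $G_U$ on $U$ and $G_N$ on $N$, isomorphic over $N^\circ$, such that $G_U$ has height one and $G_N$ is a universal deformation over $O$ with canonical Frobenius lift $g\psi g^{-1}$.
\end{prop}

\begin{proof}
Formal groups of height one over a $p$-adic base correspond to pro-\'etale $\Z_p^\times$-torsors modulo $p$, through $G\mapsto\mathrm{Isom}(\widehat\G_m,G)$; see \cite[Ch.4]{Kat}. Hence over $N^\circ$ the group $G^1$ is the twist of $G^0$ by a class with coefficients in $\Z_p^\times=\mu\times(1+p\Z_p)$.

The $\mu$-component of this class compares the torsors of $(p-1)$st roots of the two Hasse invariants, $t$ and $g(t)$. Their ratio is a $\Delta$-invariant element of $1+tO$, so it has an invariant $(p-1)$st root. The $\mu$-component is therefore trivial. We are left with a class $\lambda\in H^1(N^\circ,\Z_p)$, using $1+p\Z_p\cong\Z_p$.

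Let $D_U=(B/p)^\mu$, $D_N=(O/p)^\Delta$ and $D_\circ=(K/p)^\Delta$. The groups $\mu$ and $\Delta$ have order prime to $p$, so Artin--Schreier--Witt theory gives
\[H^1(N^\circ,\Z_p)=W(D_\circ)/(\mathrm{Fr}-1),\]
and similarly for $U$ and $N$. By (\ref{mv}) and the vanishing of $H^1(\X_0,\OO)$, we have $D_\circ=D_U+D_N$. Successive approximation along the Verschiebung filtration gives $W(D_\circ)=W(D_U)+W(D_N)$. Thus $\lambda=\lambda_U+\lambda_N$ for classes defined on $U$ and $N$.

Let $G_U$ be the twist of $G^0|_U$ by $\lambda_U$, and let $G_N$ be the twist of $G^1$ by $-\lambda_N$. These are isomorphic over $N^\circ$. The class $\lambda_N$ becomes trivial over $O$ after extending $\kappa$ to $\kappa\otimes\overline\F_p$. So $G_N$ is again a universal deformation, with the same canonical Frobenius lift as $G^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thc}]
Fix an isomorphism $G_U\cong G_N$ over $N^\circ$. The lines of invariant differentials glue to a line bundle $\omega$ on $\X$. The Hasse invariants glue to a section of $\omega^{p-1}$ on $\X_0$ with divisor $S$. So $\omega^{p-1}\cong\OO(p-1)$ on $\X_0$, and hence $\omega\cong\OO(1)$ on $\X_0$. This isomorphism lifts to $\X$, since $H^1(\X_0,\OO)=0$.

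By Theorem~\ref{ghm}, the pair $(O,G_N)$ is realised by an $\E_\infty$-ring $E$ with an action of $\Delta$. Let $E'$ be the \'etale extension of $E^\circ$ with $\pi_0E'=K'$ \cite[Th.7.5.0.6]{HA}. It is ordinary and carries an action of $\mu\times\Delta$. Its Frobenius lift is the unique extension of $g\psi g^{-1}$ to $K'$.

By Theorem~\ref{kone} and Lemma~\ref{equivariant}, the triple $(B,\varphi,G_U)$ is realised by an $\E_\infty$-ring $A$ with an action of $\mu$. Let $\Delta$ act trivially on $A$. Propositions~\ref{global} and~\ref{groups} say that $B\to K'$ is an equivariant morphism of triples. It therefore lifts to a $(\mu\times\Delta)$-equivariant map $A\to E'$. Form the pullback of $\E_\infty$-rings
\[M=A^{h\mu}\times_{(E')^{h(\mu\times\Delta)}}E^{h\Delta},\qquad R=\tau_{\geq0}M.\]

All the groups involved have order prime to $p$. So $A^{h\mu}$, $E^{h\Delta}$ and $(E')^{h(\mu\times\Delta)}$ have even homotopy, given in degree $2j$ by $\omega^j(U)$, $\omega^j(N)$ and $\omega^j(N^\circ)$. Comparing the Mayer--Vietoris sequence of $M$ with (\ref{mv}) yields
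\[\pi_{2j}M=H^0(\X,\OO(j)),\qquad\pi_{2j-1}M=H^1(\X,\OO(j)),\]
multiplicatively in even degrees. Hence $\pi_*R=\Z_p[x,y]$.

The ring maps $R\to A$ and $R\to E$ preserve Hasse invariants. So $v_1\in\pi_*R/p$ has divisor $S$, and is a unit multiple of $f$. Moreover, $v_2$ is invertible along $S$. Thus $v_1$ and $v_2$ are coprime in $\F_p[x,y]$, and $R$ has finite height.
\end{proof}

\subsection{Proof of Theorem~\ref{tha}}\label{proofa}

\begin{proof}[Proof of Theorem~\ref{tha}]
Necessity follows from Corollary~\ref{squarefree} and Lemma~\ref{numerics}.

For sufficiency, we first find a polynomial $\E_\infty$-ring $R_p$ of type $(a,b)$ over $\Z_p$ for each $p\in P$. For odd $p$, use Lemma~\ref{numerics} and Theorem~\ref{thc}. The $2$-admissible pairs are $(1,1)$ and $(1,3)$, up to order. The compactified modular curves for $\Gamma_1(5)$ and $\Gamma_1(3)$ are the weighted projective lines with these weights, and $\omega=\OO(1)$ on both \cite[\S2]{Mei}. So the $2$-completed connective covers of $\Tmf_1(5)$ and $\Tmf_1(3)$ \cite{HL16} have the required homotopy rings. They have finite height because generalised elliptic curves have height at most two.

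Put $\Pi=\prod_{p\in P}R_p$. The generators of the $R_p$ define a map $\Q[x,y]\to\Pi_\Q$ from the free rational $\E_\infty$-ring on classes of degrees $2a$ and $2b$. Let
\[R=\Q[x,y]\times_{\Pi_\Q}\Pi.\]
In each degree, the Mayer--Vietoris sequence of $R$ is a finite sum of copies of
\[0\to\Z_P\to\Q\oplus\prod_{p\in P}\Z_p\to\Big(\prod_{p\in P}\Z_p\Big)\otimes\Q\to0.\]
Hence $\pi_*R=\Z_P[x,y]$. The map $R\to R_p$ identifies $\pi_*R/p$ with $\pi_*R_p/p$, so $R$ has finite height.
\end{proof}

\section{Applications}\label{appl}

We finish by reading Theorem~\ref{tha} in two ways: for almost all primes at once in \S\ref{proofd}, and one prime at a time in \S\ref{small}.

\subsection{Global polynomial rings and Theorem~\ref{thd}}\label{proofd}

\begin{proof}[Proof of Theorem~\ref{thd}]
Suppose that $(a,b)$ is $p$-admissible for all $p\nmid n$. Then $p$ is congruent to $1$ or $1+a$ modulo $b$ for all such $p$. By Dirichlet's theorem, every unit modulo $b$ is $1$ or $1+a$. So $b\in\{1,2,3,4,6\}$, and $a\equiv-2$ modulo $b$ if $b\geq3$. With $a\leq b$, this leaves the six listed pairs.

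A $p$-admissible pair always has $p\nmid ab$. For the six pairs, the converse holds. Indeed, if $p\nmid ab$ then $a$ and $b$ divide $p^2-1$, and $p-1$ has the required form:
\begin{itemize}
\item for $(1,1)$, $(1,2)$ and $(2,2)$, it is a multiple of $\lcm(a,b)$;
\item for $(1,3)$, it is $0$ or $1$ modulo $3$;
\item for $(2,4)$, it is $0$ or $2$ modulo $4$;
\item for $(4,6)$, it is $0$, $4$, $6$ or $10$ modulo $12$.
\end{itemize}
The first claim now follows from Theorem~\ref{tha}.

For the last claim, let $\Sigma$ be a set of odd primes. Apply Theorem~\ref{thc} to the type $(1,1)$, taking $f$ irreducible for $p\in\Sigma$ and a product of $p-1$ distinct linear forms for odd $p\notin\Sigma$. Assemble these rings, and any choice at $p=2$, as in \S\ref{proofa}. An equivalence of homotopy ring spectra preserves $v_1\in\pi_*R/p$, and hence the number of its irreducible factors. So the resulting ring spectrum determines $\Sigma$.
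\end{proof}

Existence for the six pairs can also be obtained from modular curves alone; over $\Z$, one mixes $\Tmf_1(5)$ with $\Tmf_1(6)$ at the prime $5$. Theorem~\ref{thb} is what rules out all other degrees, and Theorem~\ref{thc} supplies the continuum of examples.

\subsection{Small primes}\label{small}

\begin{example}
The $p$-admissible pairs with $a\leq b$ at the first three primes are as follows.
\begin{center}
\begin{tabular}{|c|l|}
\hline
$p=2$ & $(1,1)$, $(1,3)$\\
\hline
$p=3$ & $(1,1)$, $(1,2)$, $(2,2)$, $(2,4)$, $(2,8)$\\
\hline
$p=5$ & $(1,1)$, $(1,2)$, $(1,3)$, $(1,4)$, $(2,2)$, $(2,4)$,\\
 & $(3,4)$, $(4,4)$, $(4,6)$, $(4,8)$, $(4,12)$, $(4,24)$\\
\hline
\end{tabular}
\end{center}
\end{example}

\begin{example}
At height one, adjoining a $(p-1)$st root of $v_1$ to the homotopy ring of $\BP\langle1\rangle$ gives that of $\ku_{(p)}$. This has no analogue at height two. The pair $(1,p^2-1)$ is not $p$-admissible for odd $p$, so no $\E_\infty$-ring of finite height has homotopy ring $\Z_{(p)}[v_1^{1/(p-1)},v_2]$. On the other hand, $(p-1,b)$ is $p$-admissible for every $b\mid p^2-1$, so the degrees obtained by adjoining a root of $v_2$ always occur.
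\end{example}

With more generators, the height two locus has positive dimension, and Theorem~\ref{ghm} no longer supplies the $K(2)$-local part of the construction. One restriction survives. If a prime $p\in P$ divides the weight of a generator, then no $v_i$ contains a pure power of that generator, so the height is infinite. Over $\Z$, all generators must therefore have degree two.

\begin{question}
Is there an $\E_\infty$-ring of finite height with homotopy ring $\Z[x_1,\dots,x_r]$, with all $|x_i|=2$, for some $r\geq3$?
\end{question}

\end{document}
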